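\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\title[Gradient bounds for the $p$-Laplace system]{Riesz potential bounds for the gradient of solutions to the $p$-Laplace system in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirichlet problem for the $p$-Laplace system is studied in an arbitrary convex subset of $\R^n$. For every $p>1$ and every $n\ge2$, the function $|\nabla u|^{p-1}$ is shown to be bounded, pointwise and up to the boundary, by the Riesz potential of order one of the modulus of the right-hand side. The constant does not depend on the domain. In particular, right-hand sides in the Lorentz space $L^{2,1}$ give globally Lipschitz solutions in the plane, the case missing from a theorem of Cianchi and Maz'ya. A local version extends the vectorial gradient potential estimate of Kuusi and Mingione to all $p>1$.
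\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of the gradient of solutions $u:\Om\to\R^N$ to the problem
\begin{equation}\label{dir}
\begin{cases}
-\dv\big(|\nabla u|^{p-2}\nabla u\big)=f&\text{in }\Om\\
u=0&\text{on }\partial\Om,
\end{cases}
\end{equation}
where $\Om$ is an open convex set in $\R^n$, $n\ge2$, $N\ge1$ and $1<p<\infty$.

When $p=2$, classical bounds for the Green function of a convex set (see \cite{Fr}) give
\begin{equation}\label{main}
|\nabla u(x)|^{p-1}\le C\int_\Om\frac{|f(y)|}{|x-y|^{n-1}}\,dy\quad\text{for a.e. }x\in\Om.
\end{equation}
We prove that \eqref{main} holds for every $p>1$ and every $N\geq 1$, with $C=C(n,N,p)$. Gradient estimates for \eqref{dir} in Lebesgue, Lorentz and Orlicz norms are thereby reduced to mapping properties of a linear integral operator.

Two lines of research lead to this question. The first concerns global Lipschitz bounds. Cianchi and Maz'ya proved that $\nabla u$ is bounded in a bounded convex domain if $f\in L^{n,1}$ and $n\ge3$, first for equations \cite{CM1} and then for systems \cite{CM2}. This space is optimal already for the Laplacian \cite{Ci}. Their method involves integrals of $|f|^2$, and for $n=2$ it requires more than $f\in L^{2,1}$. A loss in the plane also occurs in the later results of \cite{BM,DP}, which cover nonuniformly elliptic problems. In the interior, $L^{2,1}$ is known to suffice \cite{KM2}. A bound for the decreasing rearrangement of $|\nabla u|$ was obtained in \cite{CM3} for single equations with $2\le p<n$. Inequality \eqref{main} settles the planar case for problem \eqref{dir}, and gives the rearrangement bound for systems and for all $p>1$.

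The second line concerns pointwise bounds. For single equations, interior estimates of the form \eqref{main} are due to Mingione \cite{Mi} for nonlinear operators with $p=2$, to Duzaar and Mingione \cite{DM} for $2-\frac1n<p\le2$, and to Kuusi and Mingione \cite{KM1} for $p\ge2$. Dong and Zhu \cite{DZ} reached $p>\frac{3n-2}{2n-1}$, and also treated domains with a Dini continuous normal. For smaller $p$, the estimates of \cite{DZ,NP} involve larger, nonlinear potentials. The closest result for systems is the interior estimate of Kuusi and Mingione \cite{KM3} for $p\geq 2$. To the best of our knowledge, for systems with $p\ne2$ the bound \eqref{main} was not known up to the boundary of a convex domain, and for $p$ close to $1$ it was not known in the interior either. We claim no novelty for the interior estimate when $N=1$. Neumann conditions and non-power nonlinearities, which are admitted in \cite{CM1,CM2}, are not treated here.

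The proof has to overcome two obstacles. First, the truncation argument that compares a scalar solution with a $p$-harmonic function produces, for systems, terms without a sign. Moreover, if $p\le2-\frac1n$, the $L^1$ norm of $f$ does not control that of $\nabla u$. Second, solutions in a convex domain need not be of class $C^{1,\alpha}$ up to the boundary, in contrast with the case of smoother domains (see \cite{An} for equations). The deviations of the boundary from a hyperplane need not even be summable over dyadic scales.

Against the first obstacle we use the scheme by which Barletta, Cianchi and Marino \cite{BCM} prove the boundedness of solutions to problems with Orlicz growth, and whose roots are in the work of De Giorgi, Maz'ya \cite{Ma} and Talenti \cite{Ta}. A Caccioppoli inequality on superlevel sets is combined with the coarea formula and an isoperimetric inequality, and the outcome is a differential inequality involving a distribution function. We apply this scheme twice. Applied to the distance between $u$ and a nearly affine map, it shows that the set where this distance is not small contributes only errors of higher order. The terms without a sign live on that set. Hence the system can be linearized in $L^1$, for every $p>1$. Applied to the energy density of a $p$-harmonic map, the scheme gives a maximum principle that is uniform over all convex sets.

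The second obstacle is removed by a sign. In the linearized system the shape of the boundary acts as a source term. Convexity forces this term to decrease the modulus of the slope of $u$, by an amount comparable with the deviation from flatness. The gain absorbs the errors that are not summable.

Several other ingredients are borrowed. The alternative between a degenerate regime and a linearized one, with a compactness argument for $L^1$ data, follows \cite{KM3}; see also \cite{DHM}. The test function in Lemma \ref{tail} is a vectorial form of those of Kilpel\"ainen and Mal\'y \cite{KiMa}. The subsolution property of the energy density is due to Uhlenbeck \cite{Uh}, and its use in convex domains appears in \cite{BL,CM2}. The kernel in Section \ref{proofs} is a smooth version of Carleman's half-sphere means. For linear scalar equations, the favourable effect of convexity on boundary slopes is exploited in \cite{LW}.

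\section{Background}

We write $x=(x',x_n)$ and $n'=\frac n{n-1}$. The balls of radius $r$ centered at $0$ in $\R^n$ and $\R^{n-1}$ are $B_r$ and $B_r'$, and $B_r^+=B_r\cap\{x_n>0\}$. Matrices carry the Euclidean product $\xi:\zeta$ and its norm. The mean value of $v$ over $D$ is $v_D=\fint_Dv$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n,N,p$ and on the exponent $\kappa$ of Theorem \ref{local}.

\subsection{Solutions and truncations}
Set $V(\xi)=|\xi|^{p-2}\xi$. Let $\Om$ be a nonempty open convex set, possibly $\R^n$, let $B$ be a ball, and let $f\in L^1(B;\R^N)$. We call $u$ a \emph{solution in $B$ relative to $\Om$}, with datum $f$, if $u\in W^{1,p}(B;\R^N)$, $u=0$ a.e. in $B\setminus\Om$, and
\begin{equation}\label{weak}
\int V(\nabla u):\nabla\varphi\,dx=\int f\cdot\varphi\,dx
\end{equation}
for every $\varphi\in C_c^\infty(\Om\cap B;\R^N)$. Since $\Om\cap B$ is convex, every function in $W_0^{1,p}(B)$ that vanishes a.e. outside $\Om$ belongs to $W_0^{1,p}(\Om\cap B)$. Such a function is therefore admissible in \eqref{weak} if it is bounded, or if $f=0$. For $r,\lambda>0$, the map $u(rx)/(\lambda r)$ is a solution relative to $\Om/r$, with datum $r\lambda^{1-p}f(rx)$.

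For $t>0$ and $y\in\R^N$ let $T_t(y)=\min\{1,t/|y|\}\,y$. If $z$ is a Sobolev map, then
\begin{equation}\label{trunc}
\nabla T_t(z)=\nabla z\ \text{ a.e. in }\{|z|\le t\},\qquad
\nabla T_t(z)=\frac t{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big)\nabla z\ \text{ a.e. in }\{|z|>t\}.
\end{equation}

\subsection{Convex sets}
If $D$ is a bounded open convex set, then
\begin{equation}\label{isop}
\Big(\frac{|E|}{|D|}\Big)^{1/n'}\le C\diam(D)\,\frac{{\rm Per}(E;D)}{|D|},\qquad
\fint_D|v-v_D|\le C\diam(D)\fint_D|\nabla v|
\end{equation}
for $E\subset D$ with $|E|\le|D|/2$ and for $v\in W^{1,1}(D)$, with $C=C(n)$. These inequalities are classical when $B_1\subset D\subset B_n$, see \cite{Ma}. By John's lemma, a general $D$ is the image of such a set under an affine map whose linear part has operator norm at most $\diam(D)$, and \eqref{isop} follows by a change of variables.

If $0\in\overline\Om$, we set $D_r=\Om\cap B_r$. By convexity, $|D_{2r}|\le2^n|D_r|$. The sets $\Om/r$ increase, as $r\downarrow0$, to an open convex cone, the tangent cone of $\Om$ at $0$.

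\subsection{The linearized system}
For $\xi\ne0$ let $A_\xi=DV(\xi)$, that is,
\[
A_\xi\zeta=|\xi|^{p-2}\Big(\zeta+(p-2)\frac{\xi:\zeta}{|\xi|^2}\,\xi\Big),
\]
and let $\mathcal L_\xi\varphi=\dv(A_\xi\nabla\varphi)$. In this subsection $\frac12\le|\xi|\le M$, and constants may depend on $M$. Define the increasing functions $q(t)=(1+t)^{p-2}t$ and $Q(t)=tq(t)$. The standard inequalities for $V$ and Taylor's formula show that $W=V(\xi+\zeta)-V(\xi)$ satisfies
\begin{equation}\label{alg}
W:\zeta\ge cQ(|\zeta|),\qquad|W|\le Cq(|\zeta|),\qquad|W-A_\xi\zeta|\le CQ(|\zeta|).
\end{equation}

\begin{lemma}\label{linear}
Assume that $Z\in L^1(B_{1/4};\R^N)$ and $|\int Z\cdot\mathcal L_\xi\varphi|\le\eps\|\nabla\varphi\|_\infty$ for every $\varphi\in C_c^\infty(B_{1/4};\R^N)$. Then there is a smooth solution $H$ to $\mathcal L_\xi H=0$ in $B_{1/4}$ such that
\[
\|Z-H\|_{L^1(B_{1/4})}\le C\eps,\qquad\|H\|_{C^2(B_{1/8})}\le C\big(\|Z\|_{L^1(B_{1/4})}+\eps\big).
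\]
\end{lemma}

\begin{proof}
By the Hahn--Banach and Riesz theorems, $\mathcal L_\xi Z=\dv\nu$ in $B_{1/4}$ for a matrix-valued measure $\nu$ of total variation at most $\eps$. The symmetric elliptic system $\mathcal L_\xi$ has constant coefficients, and so has a fundamental matrix $\Gamma$ with $|\nabla\Gamma(x)|\le C|x|^{1-n}$. Take $H=Z-\Gamma*\dv\nu$ and use the interior estimates for $\mathcal L_\xi$; see \cite[Chapter 6]{Mo}.
\end{proof}

\section{Main results}

The global estimate and its consequences are stated in Subsection \ref{secglobal}. They follow from the local estimate of Subsection \ref{seclocal}.

\subsection{Global estimates}\label{secglobal}
Given $f\in L^1(\Om;\R^N)$, a weak solution to \eqref{dir} is a map $u\in W_0^{1,p}(\Om;\R^N)$ that satisfies \eqref{weak} for every $\varphi\in C_c^\infty(\Om;\R^N)$.

\begin{theorem}\label{global}
Let $n\ge2$, $N\ge1$ and $1<p<\infty$. Let $\Om$ be an open convex set in $\R^n$, and let $f\in L^1(\Om;\R^N)$. Then every weak solution $u$ to problem \eqref{dir} satisfies inequality \eqref{main}, with $C=C(n,N,p)$.
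\end{theorem}

Denote by $f^*$ the decreasing rearrangement of $|f|$. Set $f^{**}(s)=\frac1s\int_0^sf^*$ and $\|f\|_{L^{n,1}}=\int_0^\infty f^*(s)s^{-1/n'}ds$.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{global},
\begin{equation}\label{lip}
\|\nabla u\|_{L^\infty(\Om)}^{p-1}\le C\|f\|_{L^{n,1}(\Om)}
\end{equation}
and
\begin{equation}\label{rearr}
|\nabla u|^*(s)^{p-1}\le C\int_s^\infty f^{**}(r)\,r^{-1/n'}\,dr\quad\text{for }s>0,
\end{equation}
with $C=C(n,N,p)$. In particular, \eqref{lip} holds for $n=2$.
\end{corollary}

Indeed, \eqref{lip} follows from \eqref{main} by the Hardy--Littlewood inequality, and \eqref{rearr} by O'Neil's inequality for convolutions \cite{ON}.

\begin{remark}
Let $\nu$ be a finite $\R^N$-valued measure in a bounded convex set $\Om$. Solutions with datum $\nu$ are constructed as limits of weak solutions $u_j$, with $\nabla u_j\to\nabla u$ a.e.; see \cite{DHM}. If the data of $u_j$ are mollifications of $\nu$, then \eqref{main} holds for $u$, with $|f|\,dy$ replaced by $d|\nu|$. The reason is that the potentials of these data are dominated by mollifications of the potential of $|\nu|$, which converge a.e.
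\end{remark}

\begin{example}
Let $\Om$ be a bounded convex set in the plane, and assume that $\int_\Om|f|^2\log^\alpha(e+|f|)\,dx<\infty$ for some $\alpha>1$. Then $f\in L^{2,1}(\Om)$. Hence the weak solution to \eqref{dir} is Lipschitz continuous in $\Om$, for every $p$ and $N$.
\end{example}

\begin{example}
Let $\Om=B_1$ and $N=1$, and let $f\ge0$ be bounded, radial and supported in $B_\rho$. Then $|\nabla u(x)|^{p-1}=(n|B_1|)^{-1}|x|^{1-n}\int f$ for $|x|>\rho$. The two sides of \eqref{main} are thus comparable for $2\rho<|x|<1$. On the other hand, at a reentrant corner of a polygon the gradient is unbounded even for $p=2$ and $f=1$. So convexity cannot be replaced by Lipschitz regularity.
\end{example}

\subsection{Local estimates}\label{seclocal}

\begin{theorem}\label{local}
Let $n\geq 2$, $N\geq 1$, $1<p<\infty$ and $\kappa>p-1$. Let $u$ be a solution in a ball $B$ relative to an open convex set $\Om$, with datum $f$. Then, for a.e. $x\in\Om\cap B$ and every $R$ such that $B_R(x)\subset B$,
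\begin{equation}\label{locest}
|\nabla u(x)|\le C\bigg(\int_{B_R(x)}\frac{|f(y)|}{|x-y|^{n-1}}\,dy\bigg)^{\frac1{p-1}}+\frac CR\bigg(\fint_{B_R(x)}|u|^\kappa\,dy\bigg)^{\frac1\kappa},
\end{equation}
with $C=C(n,N,p,\kappa)$.
\end{theorem}

The choice $\Om=\R^n$ gives the interior estimate. In that case any constant may be subtracted from $u$.

\section{Two estimates via distribution functions}

By Jensen's inequality, it suffices to prove Theorem \ref{local} for $\kappa$ close to $p-1$. From now on we assume that
\begin{equation}\label{exponents}
\kappa=(p-1)(1+\beta),\qquad\gamma=p-1-\beta>0,\qquad\kappa<\min\{p,\gamma n'\},
\end{equation}
which holds for all small $\beta>0$.

The first lemma concerns the superlevel sets of $|u-\ell|$, where $\ell$ is a Lipschitz map. Its point is that the exponent of $X$ in \eqref{t3} exceeds $1$.

\begin{lemma}\label{tail}
Let $u$ be a solution in $B_1$ relative to $\Om$. Let $\ell:B_1\to\R^N$ be a Lipschitz map that vanishes outside $\Om$, with $|\nabla\ell|\le M$. Let $0<h\le1$, and set
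\[
z=u-\ell,\qquad E_t=B_{3/4}\cap\{|z|>t\},\qquad X=\int_{B_1\cap\{|z|>h\}}|z|^\kappa+\int_{B_1}|f|.
\]
Then, with $C$ depending also on $M$ and $h$,
\begin{gather}
\int_{E_{2h}}|z|^{-1-\beta}|\nabla u|^p\le CX,\label{t1}\\
|E_t|\le C(Xt^{-\gamma})^{n'}\quad\text{for }t\ge3h.\label{t2}
\end{gather}
If $X\le1$, then, with $\theta=(n'-1)\min\{1/p,1/p'\}$,
\begin{equation}\label{t3}
\int_{E_{3h}}\Big(1+|z|^\kappa+|\nabla u|^{p-1}+\frac{|\nabla u|}{|z|}\Big)\le CX^{1+\theta}.
\end{equation}
\end{lemma}

\begin{proof}
Set $\varrho(s)=(1-(h/s)^\beta)_+$ and $\Theta(y)=\varrho(|y|)^p\,y/|y|$. The map $\Theta$ is of class $C^1$, vanishes for $|y|\le h$, and satisfies $|\Theta|\le1$. For $s=|y|>h$ the matrix $D\Theta(y)$ is symmetric. Its eigenvalues are among the numbers $(\varrho^p)'(s)$ and $\varrho(s)^p/s$, which lie between $c\varrho(s)^ps^{-1-\beta}$ and $C\varrho(s)^{p-1}$.

Let $\eta\in C_c^\infty(B_1)$, with $0\le\eta\le1$ and $\eta=1$ in $B_{3/4}$, and write $\varrho=\varrho(|z|)$. Choose $\varphi=\eta^p\Theta(z)$ in \eqref{weak}. Since $\nabla z=\nabla u-\nabla\ell$, we obtain
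\[
c\int(\eta\varrho|\nabla u|)^p|z|^{-1-\beta}\le C\int(\eta\varrho|\nabla u|)^{p-1}+\int|f|.
\]
Young's inequality and the definition of $\kappa$ show that the left-hand side is at most $CX$. As $\varrho\ge c$ where $|z|>2h$,
\begin{equation}\label{cacc}
\int_{\{|z|>2h\}}\eta^p|z|^{-1-\beta}|\nabla u|^p\le CX.
\end{equation}
This proves \eqref{t1}.

Consider the weighted distribution function $\mu(t)=\int_{\{|z|>t\}}\eta^{pn'}$. Apply the isoperimetric inequality, in the form of the Sobolev inequality in $BV(\R^n)$, to $\eta^p\chi_{\{|z|>t\}}$. By the coarea formula,
\begin{equation}\label{diffineq}
c\,\mu(t)^{1/n'}\le-\frac d{dt}\int_{\{|z|>t\}}\eta^p\big|\nabla|z|\big|+C\,|\{|z|>t\}|\quad\text{for a.e. }t>0.
\end{equation}
Multiply by $t^{\gamma-1}$ and integrate over $(2h,\infty)$. Since $\gamma-p=-1-\beta$ and $\gamma<\kappa$, on the set $\{|z|>2h\}$ we have
\[
|z|^{\gamma-1}|\nabla z|\le|z|^{-1-\beta}|\nabla u|^p+C|z|^\kappa,\qquad |z|^\gamma\leq C|z|^\kappa.
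\]
Hence, by \eqref{cacc},
\[
\int_{2h}^\infty t^{\gamma-1}\mu(t)^{1/n'}dt\le C\int_{\{|z|>2h\}}\big(\eta^p|z|^{\gamma-1}|\nabla z|+|z|^\gamma\big)\le CX.
\]
The function $\mu$ is non-increasing and $|E_t|\le\mu(t)$. Restricting the first integral to the interval $(2t/3,t)$ gives \eqref{t2}.

Since $\gamma n'>\kappa$, an integration of \eqref{t2} yields $\int_{E_{3h}}(1+|z|^\kappa)\le CX^{n'}$. By H\"older's inequality, \eqref{t1}, and $p>1+\beta$,
\[
\int_{E_{3h}}|\nabla u|^{p-1}\le CX^{1/p'}\Big(\int_{E_{3h}}|z|^\kappa\Big)^{1/p},\qquad
\int_{E_{3h}}\frac{|\nabla u|}{|z|}\le CX^{1/p}|E_{3h}|^{1/p'}.
\]
Inequality \eqref{t3} follows.
\end{proof}

The second lemma is the local maximum principle, with a constant independent of the convex set. Let $0\in\overline\Om$, and let $\A$ be a measurable field of symmetric matrices with eigenvalues between $\min\{1,p-1\}$ and $\max\{1,p-1\}$. A Lipschitz function $P$ is called a \emph{subsolution in $D_r$} if $\int_{D_r}\A\nabla P\cdot\nabla\phi\le0$ for every Lipschitz function $\phi\ge0$ with compact support in $B_r$. The function $\phi$ need not vanish on $\partial\Om$.

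\begin{lemma}\label{max}
If $P\ge0$ is a subsolution in $D_r$, then $\sup_{D_{r/2}}P\le C\fint_{D_r}P$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $\fint_{D_1}P=1$. Let $k=2n$, let $\eta$ be as in the previous proof, and set
\[
U=\eta^kP,\qquad\overline U=\sup_{D_1}U,\qquad\mu(t)=|D_1\cap\{U>t\}|/|D_1|.
\]
For $t>0$ choose $\phi=\eta^k(U-t)_+$. On $\{U>t\}$,
\[
\A\nabla P\cdot\nabla\phi=\A\big(\nabla U-P\nabla\eta^k\big)\cdot\big(\nabla U+(1-t/U)P\nabla\eta^k\big),
\]
and $P^2|\nabla\eta^k|^2\le CU^{2-2/k}P^{2/k}$. By Young's and H\"older's inequalities,
\[
\frac1{|D_1|}\int_{D_1\cap\{U>t\}}|\nabla U|^2\le C\,\overline U^{\,2-2/k}\mu(t)^{1-2/k}.
\]
If $t\ge2$, then $\mu(t)\le\frac12$. The coarea formula and \eqref{isop} then give
\[
y(t):=\int_t^\infty\mu(s)^{1/n'}ds\le\frac C{|D_1|}\int_{D_1\cap\{U>t\}}|\nabla U|\le\Lambda\,\mu(t)^{1-1/k},\qquad\Lambda=C\,\overline U^{\,1-1/k}.
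\]
Thus $y(2)\le\Lambda$ and $y\le\Lambda(-y')^\alpha$ a.e. in $(2,\infty)$, where $\alpha=(1-\frac1k)n'>1$. If $\overline U>2$, integrate the inequality $1\le-\Lambda^{1/\alpha}y'y^{-1/\alpha}$ over $(2,\overline U)$. The result is $\overline U-2\le\frac\alpha{\alpha-1}\Lambda$, whence $\overline U\le C$.
\end{proof}

\section{Blow-ups and compactness}

The goal of this section is Lemma \ref{dich}: if the datum is small, then at some controlled scale the solution is either small or nearly affine. We start with $p$-harmonic maps. The Lipschitz bound below is known \cite{BL}; we need it with a constant independent of $\Om$.

\begin{lemma}\label{hom}
Let $0\in\overline\Om$, and let $w$ be a solution in $B_1$ relative to $\Om$, with datum $0$. Then
\begin{equation}\label{homlip}
\|\nabla w\|_{L^\infty(B_{1/4})}\le C\|w\|_{L^p(B_1)}.
\end{equation}
Moreover, there exist radii $r_i\to0$ and a matrix $\xi$, with $|\xi|\le\|\nabla w\|_{L^\infty(B_{1/4})}$, such that
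\begin{equation}\label{blow}
\frac{w(r_ix)-w(0)}{r_i}\to\chi_{\mathcal C}(x)\,\xi x\quad\text{uniformly in }B_1,
\end{equation}
where $\mathcal C$ is the tangent cone of $\Om$ at $0$.
\end{lemma}

\begin{proof}
\emph{Step 1: regularization.} Replacing $\Om$ by $\Om\cap B_2$, we may assume that it is bounded. Let $\Om_j\supset\Om$ be smooth convex sets converging to $\Om$ in the Hausdorff distance. Let $w_j$ minimize $\int_{B_1}(j^{-2}+|\nabla v|^2)^{p/2}$ in $w+W_0^{1,p}(\Om_j\cap B_1)$. Then $\limsup\|\nabla w_j\|_p\le\|\nabla w\|_p$, and every weak limit point of $w_j$ lies in $w+W_0^{1,p}(\Om\cap B_1)$. Since $w$ is the only minimizer of the $p$-energy in this class, $w_j\to w$ strongly in $W^{1,p}(B_1)$.

We use the known fact that minimizers of the regularized energy are smooth in the interior, and up to any smooth portion of the boundary on which they vanish. H\"older continuity of the gradient follows by odd reflection in normal coordinates, see \cite{Ha} and the interior results of \cite{AF,GM}. Schauder theory then applies. So $w_j$ is smooth in $\overline\Om_j\cap B_1$.

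Omit the index $j$, and set
\[
v=(j^{-2}+|\nabla w|^2)^{1/2},\quad P=\frac{v^p}p,\quad F=v^{\frac{p-2}2}\nabla w,\quad Y^\alpha=v^{p-2}\nabla w^\alpha,\quad\A_{ik}=\delta_{ik}+(p-2)\frac{\partial_iw\cdot\partial_kw}{v^2}.
\]
With summation over repeated indices, $(\A\nabla P)_i=\partial_kY_i^\alpha\,\partial_kw^\alpha$. Since $\dv Y^\alpha=0$ and $|\nabla v|\le|\nabla^2w|$,
\[
\dv(\A\nabla P)=v^{p-2}\big(|\nabla^2w|^2+(p-2)|\nabla v|^2\big)\ge c|\nabla F|^2.
\]
On $\partial\Om\cap B_1$, the fields $\nabla w^\alpha$ and $Y^\alpha$ are parallel to the outer normal $\mathbf n$. Denoting the tangential divergence by $\dv_T$, we find there
\[
\A\nabla P\cdot\mathbf n=\partial_{\mathbf n}w^\alpha\,(\partial_{\mathbf n}Y^\alpha\cdot\mathbf n)=-\partial_{\mathbf n}w^\alpha\dv_TY^\alpha=-v^{p-2}|\partial_{\mathbf n}w|^2\dv_T\mathbf n\le0,
\]
by convexity. Hence, for every Lipschitz $\phi\ge0$ with compact support in $B_1$,
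\begin{equation}\label{boch}
\int_{D_1}\A\nabla P\cdot\nabla\phi+c\int_{D_1}|\nabla F|^2\phi\le0.
\end{equation}

\emph{Step 2: the Lipschitz bound.} Apply Lemma \ref{max} to $P$ in $D_{1/2}$ and let $j\to\infty$. For the original map $w$ we obtain
\[
\|\nabla w\|_{L^\infty(B_{1/4})}^p\le\frac C{|D_1|}\int_{B_{1/2}}|\nabla w|^p.
\]
For a cut-off function $\eta$ in $B_1$, the Poincar\'e and Caccioppoli inequalities give
\[
\int|\eta w|^p\le C|D_1|^{p/n}\int|\nabla(\eta w)|^p,\qquad\int|\nabla(\eta w)|^p\le C\int|w|^p|\nabla\eta|^p.
\]
Use the second inequality once, and then both of them $n$ times, on nested balls between $B_{1/2}$ and $B_1$. This yields $\int_{B_{1/2}}|\nabla w|^p\le C|D_1|^p\int_{B_1}|w|^p$, and \eqref{homlip} follows.

\emph{Step 3: the blow-up.} Return to the regularized problem. By Lemma \ref{max}, $P$ is bounded in $D_{1/4}$ uniformly in $j$. Dividing $P$ by a constant and $F$ by its square root, we may assume that $P\le1$ there. Set
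\[
M(r)=\sup_{D_r}P,\qquad\omega(r)=\fint_{D_r}|F-F_{D_r}|.
\]
Fix $r\le\frac18$, and let $g=M(2r)-P$ and $\sigma=\frac12\fint_{D_r}g$. Given $\eps>0$, choose $\phi=\eta^2/(g+\eps)$ in \eqref{boch}, where $\eta$ is a cut-off function between $B_r$ and $B_{2r}$. We obtain
\begin{equation}\label{log}
\fint_{D_r}|\nabla\log(g+\eps)|^2\le Cr^{-2}.
\end{equation}
Next use \eqref{boch} with a cut-off function between $B_{r/2}$ and $B_r$. By \eqref{isop}, and by \eqref{log} with $\eps\to0$,
\begin{equation}\label{osc}
\omega(r/2)^2\le Cr^2\fint_{D_{r/2}}|\nabla F|^2\le Cr\fint_{D_r}|\nabla g|\le C\Big(\fint_{D_r}g^2\Big)^{1/2}\le C\sigma^{1/2}.
\end{equation}
Suppose that $\sigma>0$. The function $U=\big(\log\frac\sigma{g+\eps}\big)_+$ is a convex non-decreasing function of $P$, hence a subsolution in $D_r$. It vanishes on $\{g\ge\sigma\}$, which has measure at least $\sigma|D_r|$ in $D_r$, because $0\le g\le1$. Thus \eqref{isop} and \eqref{log} give $\fint_{D_r}U\le C/\sigma$. By Lemma \ref{max}, on letting $\eps\to0$,
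\[
M(2r)-M(r/2)=\inf_{D_{r/2}}g\ge\sigma e^{-C/\sigma}.
\]
Together with \eqref{osc}, this shows that $\Phi(\omega(r/2))\le M(2r)-M(r/2)$, where $\Phi$ is a continuous, strictly increasing function, independent of $j$, with $\Phi(0)=0$. Therefore $\sum_{k\ge4}\Phi(\omega(2^{-k}))\le2$.

This inequality is preserved as $j\to\infty$. So, for the original map, the mean oscillation of $|\nabla w|^{(p-2)/2}\nabla w$ over $D_{2^{-k}}$ tends to $0$. Along a subsequence $r_i$ of these radii, $\nabla w(r_i\,\cdot)$ therefore converges in measure in $\mathcal C\cap B_1$ to a constant $\xi$. By \eqref{homlip}, we may assume that the left-hand side of \eqref{blow} converges uniformly. The limit vanishes at $0$ and outside $\mathcal C$, and has gradient $\xi$ in $\mathcal C\cap B_1$. This proves \eqref{blow}.
\end{proof}

\begin{lemma}\label{comp}
There exists $\rho_0=\rho_0(n,p,\kappa)\in(0,\frac14]$ with the following property. Let $u_j$ be solutions in $B_1$ relative to convex sets $\Om_j$, with data $f_j$. Assume that $0\in\overline\Om_j$, $\fint_{B_1}|u_j|^\kappa\le1$ and $\|f_j\|_1\to0$. Then, along a subsequence,
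\begin{itemize}
\item[(i)] $\overline{\Om_j\cap B_1}$ converges in the Hausdorff distance to a compact convex set, with interior $\Om_\infty$, and each compact subset of $\Om_\infty$ lies in $\Om_j$ for large $j$;
\item[(ii)] $u_j\to w$ a.e. and in $L^\kappa(B_{1/2})$, where $\|w\|_{L^p(B_{\rho_0})}\le C$ and $w=0$ a.e. outside $\Om_\infty$;
\item[(iii)] if $\Om_\infty\ne\emptyset$, then $w$ is a solution in $B_{\rho_0}$ relative to $\Om_\infty$, with datum $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Blaschke's selection theorem and convexity. For $r\le1$ and $t>0$ set
\[
Y_j(r,t)=t^{p-\kappa}\int_{B_r\cap\{|u_j|>t/2\}}|u_j|^\kappa+t\|f_j\|_1.
\]
Apply Lemma \ref{tail} to $u_j(r\,\cdot)/t$, with $\ell=0$ and $h=\frac12$. From \eqref{t1}, \eqref{t2}, \eqref{trunc} and Young's inequality we deduce, with $C$ depending also on $r$,
\begin{gather}
|B_{3r/4}\cap\{|u_j|>2t\}|\le C\big(t^{-p}Y_j(r,t)\big)^{n'},\label{c1}\\
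\int_{B_{3r/4}\cap\{|u_j|>t\}}\big(t|\nabla u_j|^{p-1}+|\nabla T_t(u_j)|^p\big)\le CY_j(r,t).\label{c2}
\end{gather}
Test \eqref{weak} with $\eta^pT_t(u_j)$, where $\eta$ is a cut-off function between $B_{r/2}$ and $B_{3r/4}$. By \eqref{trunc}, $V(\nabla u_j):\nabla T_t(u_j)\ge0$. Hence, by \eqref{c2},
\begin{equation}\label{c3}
\int_{B_{r/2}}|\nabla T_t(u_j)|^p\le C\int_{B_r}|T_t(u_j)|^p+CY_j(r,t).
\end{equation}
With $r=1$, this shows that $T_t(u_j)$ is bounded in $W^{1,p}(B_{1/2})$ for each $t$. By Rellich's theorem, a diagonal argument and Fatou's lemma, a subsequence of $u_j$ converges a.e. in $B_{1/2}$ to a finite limit $w$. The convergence also holds in $L^\kappa(B_{1/2})$, since $|u_j|^\kappa$ is equi-integrable by \eqref{t2}. Clearly $w=0$ a.e. outside $\Om_\infty$.

For $r\le\frac12$ and $s\ge\kappa$ it follows that
\begin{equation}\label{c4}
\limsup_{j\to\infty}Y_j(r,t)\le 2^{s-\kappa}t^{p-s}\int_{B_r\cap\{|w|\ge t/2\}}|w|^s.
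\end{equation}
By \eqref{c1} and \eqref{c4}, a bound for $w$ in $L^s(B_r)$ implies one in weak $L^{sn'}(B_{3r/4})$. Starting from $s=\kappa$ and $r=\frac12$, after finitely many steps we find $\rho_0$ such that $\|w\|_{L^p(B_{2\rho_0})}\le C$. This proves (ii).

Now take $r=2\rho_0$ and $s=p$ in \eqref{c4}, whose right-hand side then tends to $0$ as $t\to\infty$. Along a subsequence, we can thus choose $t_j\to\infty$ so slowly that $Y_j(2\rho_0,t_j)\to0$ and $v_j:=T_{t_j}(u_j)\to w$ in $L^p(B_{2\rho_0})$. Put $\Xi_j=\chi_{\{|u_j|\le t_j\}}\nabla u_j$. By \eqref{c2} and \eqref{c3}, we have that $w\in W^{1,p}(B_{\rho_0})$, that $\Xi_j\rightharpoonup\nabla w$ in $L^p(B_{\rho_0})$, and that
\[
t_j\|V(\nabla u_j)-V(\Xi_j)\|_{L^1(B_{\rho_0})}+t_j\|f_j\|_1\to0.
\]
We may assume that $V(\Xi_j)\rightharpoonup\overline V$ in $L^{p'}(B_{\rho_0})$. Then $\dv\overline V=0$ in $\Om_\infty\cap B_{\rho_0}$. For $0\le\eta\in C_c^\infty(\Om_\infty\cap B_{\rho_0})$, testing \eqref{weak} with $\eta v_j$ gives
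\[
\limsup_{j\to\infty}\int\eta\,V(\Xi_j):\Xi_j\le-\int\overline V:(w\otimes\nabla\eta)=\int\eta\,\overline V:\nabla w.
\]
Consequently $\int\eta\,(V(\Xi_j)-V(\nabla w)):(\Xi_j-\nabla w)\to0$. By strict monotonicity, $\Xi_j\to\nabla w$ in measure in $\Om_\infty\cap B_{\rho_0}$. So $\overline V=V(\nabla w)$ there, and (iii) holds.
\end{proof}

In the remaining lemmas, $u$ is a solution in $B_1$ relative to $\Om$, and one of two situations occurs:
\[
\text{\emph{interior case}: }B_1\subset\Om;\qquad\text{\emph{boundary case}: }0\in\partial\Om\text{ and }\Om\subset\{x_n>0\}.
\]
For $0<r\le1$ we set
\[
m(r)=r^{1-n}\int_{B_r}|f|,\qquad S(r)=\min_a\fint_{B_r}\Big|\frac{u-a}r\Big|^\kappa.
\]
Here $a$ ranges over $\R^N$ in the interior case, and $a=0$ in the boundary case. Note that
\begin{equation}\label{Sscale}
S(\rho)\le(r/\rho)^{n+\kappa}S(r)\quad\text{for }\rho\le r.
\end{equation}

In the interior case we set $\delta(r)=0$. A \emph{model map with slope $\xi$} is then an affine map $\ell(x)=a+\xi x$.

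In the boundary case, consider the nonnegative convex function $\psi(x')=\inf\{t:(x',t)\in\Om\}$. If $\psi$ is finite in $B_r'$, $\psi(0)=0$ and $D_r=\{x\in B_r:x_n>\psi(x')\}$, we set $\delta(r)=\|\nabla\psi\|_{L^\infty(B_r')}$. Otherwise $\delta(r)=\infty$. The function $\delta$ is non-decreasing. By convexity,
\begin{equation}\label{cyl}
\text{if }\ \{|x'|\le2r,\ \eps r\le x_n\le r\}\subset\Om\ \text{ for some }\eps\in(0,1),\ \text{ then }\ \delta(r)\le\eps.
\end{equation}
When $\delta(r)<\infty$, a \emph{model map} in $B_r$ is a map $\ell(x)=b\,(x_n-\psi(x'))_+$ with $b\in\R^N$. Its \emph{slope} is $\xi=b\otimes e_n$.

In both cases $|\ell(x)-\ell(0)|\le|\xi||x|$, and $|\nabla\ell-\xi|\le|\xi|\delta(r)$ a.e. in $D_r$. We measure the distance between $u$ and $\ell$ by
\[
e(r,\ell)=\fint_{B_r}G\Big(\frac{|u-\ell|}r\Big),\qquad G(t)=\begin{cases}t&\text{if }0\le t\le1\\t^\kappa&\text{if }t>1.\end{cases}
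\]
The quantities $m$, $S$, $\delta$ and $e$ are invariant under the rescaling $u\mapsto u(r\,\cdot)/r$.

\begin{lemma}\label{dich}
There exists $M_0=M_0(n,N,p,\kappa)\geq 1$ such that, for every $\eps>0$, there is $\vartheta=\vartheta(\eps,n,N,p,\kappa)>0$ with the following property. If $S(1)\le1$ and $m(1)\le\vartheta$, then for some $r\in[\vartheta,\frac12]$ either $S(r)\le1$, or
\[
e(r,\ell)+\delta(r)\le\eps
\]
for a model map $\ell$ whose slope satisfies $\frac12\le|\xi|\le M_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{hom}, rescaled to $B_{\rho_0}$, the limits $w$ in Lemma \ref{comp} satisfy $|\nabla w|\le M_0$ near $0$, for a constant $M_0\ge1$ as in the statement.

Suppose that the assertion fails for some $\eps$, with $\vartheta=1/j$ and solutions $u_j$. We may assume that all $u_j$ fall in the same case. After subtracting constants in the interior case, $\fint_{B_1}|u_j|^\kappa\le1$. Let $w$ be the limit given by Lemma \ref{comp}, and let $\xi$ be as in \eqref{blow}, with $\xi=0$ if $\Om_\infty$ is empty. In the boundary case $\Om_\infty\subset\{x_n>0\}$ and $w(0)=0$.

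If $|\xi|<\frac12$, then $|w-w(0)|\le\frac34r$ in $B_r$ for some small $r$. Hence $S(r)\le1$ for $u_j$ when $j$ is large, a contradiction.

So $\frac12\le|\xi|\le M_0$. In the interior case take $\ell=w(0)+\xi x$. For a small $r$ in the sequence $r_i$, we have $|w-\ell|\le\eps' r$ in $B_r$, with $\eps'>0$ as small as we wish. Since $G(t)\le1+t^\kappa$ and $u_j\to w$ in $L^\kappa$, we get $e(r,\ell)\le\eps$ for large $j$, again a contradiction.

In the boundary case, the limit in \eqref{blow} is continuous, so $\partial\mathcal C\subset\ker\xi$. Thus $\partial\mathcal C$ lies in a hyperplane through $0$, and $\mathcal C$ contains an open half-space. Since $\mathcal C\subset\{x_n>0\}$, it follows that $\mathcal C=\{x_n>0\}$ and $\xi=b\otimes e_n$. Given $\eps'\in(0,1)$, take $r=r_i$ so small that $|w-b\,(x_n)_+|\le\eps'r$ in $B_r$ and the cylinder in \eqref{cyl}, with $\eps'$ in place of $\eps$, lies in $\Om_\infty$. For large $j$ this cylinder lies in $\Om_j$, so that $\delta(r)\le\eps'$. The model map $\ell_j$ of $\Om_j$ with slope $\xi$ then satisfies $|w-\ell_j|\le(1+M_0)\eps'r$ in $B_r$. If $\eps'$ is small, we reach a contradiction as before.
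\end{proof}

\section{Proofs of Theorems \ref{global} and \ref{local}}\label{proofs}

We first analyze solutions close to a model map. In Lemmas \ref{rem} and \ref{step}, $\ell$ is a model map in $B_1$ whose slope satisfies
\begin{equation}\label{range}
\tfrac12\le|\xi|\le M_0+1,
\end{equation}
and
\[
z=u-\ell,\qquad Z=T_1(z),\qquad\E=e(1,\ell)+\delta(1)+m(1)\le1.
\]
The symbol $o(1)$ denotes a quantity bounded by a function of $\E$ that depends only on $n,N,p,\kappa$ and tends to $0$ with $\E$. We write $o(\E)=o(1)\,\E$.

Fix $h\in(0,1]$. Since $t^\kappa\le C_hG(t)$ for $t>h/3$, Lemma \ref{tail} with $h/3$ in place of $h$ gives
\begin{equation}\label{super}
\int_{B_{3/4}\cap\{|z|>h\}}\Big(1+|z|^\kappa+|\nabla u|^{p-1}+\frac{|\nabla u|}{|z|}\Big)\le C_h\E^{1+\theta},
\end{equation}
provided that $\E$ is small, depending on $h$.

\begin{lemma}\label{rem}
Let $\mathcal R=V(\nabla u)-V(\xi)-A_\xi(\nabla Z+\nabla\ell-\xi)$. Then
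\[
\int_{D_{1/2}}|\mathcal R|=o(\E),\qquad\int_{D_{1/2}}|\nabla Z|=o(1).
\]
\end{lemma}

\begin{proof}
Set $\zeta=\nabla u-\xi$, $W=V(\nabla u)-V(\xi)$ and $k=\max\{2,p\}$. Let $\eta$ be a cut-off function between $B_{1/2}$ and $B_{3/4}$, and let $\varphi=\eta^kT_h(z)$. As $V(\xi)$ is constant, \eqref{weak} gives
\[
\int_{D_1}W:\nabla\varphi\le h\,m(1).
\]
On $D_1\cap\{|z|\le h\}$, by \eqref{alg},
\begin{align*}
W:\nabla\varphi&\ge c\,\eta^kQ(|\zeta|)-C\eta^{k-1}q(|\zeta|)\big(|z|+\delta(1)\big)\\
&\ge\tfrac c2\,\eta^kQ(|\zeta|)-C\big(|z|^2+\delta(1)^2\big).
\end{align*}
The last step uses the inequality $\eta^{k-1}q(t)s\le\eps\eta^kQ(t)+C_\eps s^2$ for $0\le s\le2$. This is clear if $s\le\eps\eta t$. Otherwise it follows from $q(t)\le q(s/(\eps\eta))\le C_\eps\eta^{1-k}s$.

On $D_1\cap\{|z|>h\}$, by \eqref{trunc},
\[
V(\nabla u):\nabla T_h(z)\ge-C|\nabla u|^{p-1},\qquad|\nabla T_h(z)|+|\nabla Z|\le C+2|\nabla u|/|z|.
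\]
On this set, therefore, $-W:\nabla\varphi$, $|\mathcal R|$ and $|\nabla Z|$ are bounded above by a constant times the integrand in \eqref{super}. Since $\int_{\{|z|\le h\}}|z|^2\le Ch\,e(1,\ell)$, we conclude that
\[
\int_{D_{1/2}\cap\{|z|\le h\}}Q(|\zeta|)\le C(h+\E)\E+C_h\E^{1+\theta}.
\]
On $D_1\cap\{|z|\le h\}$ we have $\mathcal R=W-A_\xi\zeta$, so $|\mathcal R|\le CQ(|\zeta|)$ by \eqref{alg}. On the same set $|\nabla Z|\le|\zeta|+C\E$, and $t\le C(Q(t)^{1/2}+Q(t))$ for $t\geq 0$. Both assertions follow, because $h$ is arbitrary.
\end{proof}

In the boundary case one more quantity is needed. Let
\[
|y|_*^2=|y'|^2+\frac{y_n^2}{p-1},\qquad K(y)=y_nk_0(|y|_*).
\]
Here $0\le k_0\in C_c^\infty(0,s_0)$, the number $s_0$ is such that $\{|y|_*\le s_0\}\subset B_{1/4}$, and $k_0$ is normalized by $\int_{\{y_n>0\}}y_nK(y)\,dy=1$. Set
\[
J_r(g)=r^{-n-1}\int_{\{y_n>0\}}K(y/r)\,g(y)\,dy,\qquad\Psi(y)=(y',y_n+\psi(y')).
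\]
Then $J_r(y_n)=1$, and $\Psi$ preserves volume. If $\delta(r)\le1$, we have $\Psi(B_{r/4}^+)\subset D_{r/2}$, and we define
\[
\J(r,\ell)=\big|J_r\big(T_r(u-\ell)\circ\Psi\big)\big|.
\]
This quantity is also scale invariant, and $\J(r,\ell)\le Ce(r,\ell)$.

\begin{lemma}\label{step}
There exist $\tau\in(0,\frac18)$ and an integer $k_*\geq 1$, depending only on $n,N,p,\kappa$, with the following property. If $\E$ is sufficiently small, there is a model map $\ell'$, with slope $\xi'$, such that
\begin{equation}\label{decay}
|\xi'-\xi|\le C\E,\qquad e(\tau,\ell')\le\tfrac12e(1,\ell)+C\big(\delta(1)+m(1)\big).
\end{equation}
In the boundary case, moreover,
\begin{equation}\label{gain}
|\xi'|+\J(\tau,\ell')\le|\xi|+\J(1,\ell)-c\,\delta(\tau^{k_*})+Cm(1)+o(\E).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the linear system.} In the interior case set $\widetilde Z=Z$. By \eqref{weak} and Lemma \ref{rem},
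\begin{equation}\label{approx}
\Big|\int\widetilde Z\cdot\mathcal L_\xi\varphi\Big|\le\big(C\delta(1)+Cm(1)+o(\E)\big)\|\nabla\varphi\|_\infty\quad\text{for }\varphi\in C_c^\infty(B_{1/4};\R^N).
\end{equation}

In the boundary case set $\widetilde Z=Z\circ\Psi$ in $B_{1/4}^+$. This map has zero trace on $\{y_n=0\}$, and we extend it as an odd function of $y_n$. Let $\varphi\in C_c^\infty(B_{1/4};\R^N)$ vanish on $\{y_n=0\}$. Test \eqref{weak} with $\varphi\circ\Psi^{-1}$, extended by zero outside $\Psi(B^+_{1/4})$. In $D_1$ we have $\nabla\ell-\xi=-b\otimes\nabla\psi$, where $\psi$ is regarded as a function on $\R^n$. Passing to gradients in the variable $y$ produces an error bounded by
\[
C\delta(1)\Big(\int_{D_{1/2}}|\nabla Z|+\delta(1)\Big)\|\nabla\varphi\|_\infty.
\]
Hence, by Lemma \ref{rem},
\begin{equation}\label{flat}
\Big|\int_{B_{1/4}^+}A_\xi\big(\nabla\widetilde Z-b\otimes\nabla\psi\big):\nabla\varphi\Big|\le\big(Cm(1)+o(\E)\big)\|\nabla\varphi\|_\infty.
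\end{equation}
With $\hat b=b/|b|$, we have $\mathcal L_\xi\varphi=|b|^{p-2}\big(\Delta\varphi+(p-2)(\hat b\cdot\partial_n^2\varphi)\hat b\big)$. This operator commutes with the reflection in $y_n$. Applying \eqref{flat} to the odd part of a test function, we see that \eqref{approx} holds in the boundary case too.

\emph{Step 2: proof of \eqref{decay}.} Let $H$ be the map given by Lemma \ref{linear} for $\widetilde Z$. In the boundary case replace it by its odd part. Let $\pi$ be its first order Taylor polynomial at $0$. Since $\|\widetilde Z\|_{L^1(B_{1/4})}\le C\E$, for $\tau<\frac18$ we get
\begin{equation}\label{taylor}
\tau^{-n-1}\int_{B_\tau}|\widetilde Z-\pi|\le C\tau\E+\tau^{-n-1}\big(C\delta(1)+Cm(1)+o(\E)\big),
\end{equation}
with $C$ independent of $\tau$. In the interior case define $\ell'=\ell+\pi$. In the boundary case $\pi=\partial_nH(0)y_n$, and $J_\tau(\widetilde Z)-\partial_nH(0)=J_\tau(\widetilde Z-\pi)$ is bounded by a constant times the left-hand side of \eqref{taylor}. Thus \eqref{taylor} remains true with $J_\tau(\widetilde Z)y_n$ in place of $\pi$. We let $\ell'$ be the model map associated with
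\[
b'=b+J_\tau(\widetilde Z),
\]
and we note that $D_\tau\subset\Psi(B_\tau^+)$. In both cases, $|\xi'-\xi|\le C_\tau\E$, and $|\ell'-\ell|\le\tau/2$ in $B_\tau$ when $\E$ is small.

On $B_\tau\cap\{|z|\le\tau/2\}$ we have $Z=z$ and $G(|u-\ell'|/\tau)=|Z-(\ell'-\ell)|/\tau$. The contribution of this set to $e(\tau,\ell')$ is therefore controlled by \eqref{taylor}. On $B_\tau\cap\{|z|>\tau/2\}$ we have $G(|u-\ell'|/\tau)\le(2|z|/\tau)^\kappa$, and \eqref{super} applies. Altogether,
\[
e(\tau,\ell')\le C\tau\E+C_\tau\big(\delta(1)+m(1)+\E^{1+\theta}+o(\E)\big).
\]
Fix $\tau$ so that $C\tau\le\frac14$. Then \eqref{decay} holds for small $\E$.

\emph{Step 3: proof of \eqref{gain}.} By the choice of $b'$, we have $J_\tau(\widetilde Z-(b'-b)y_n)=0$. In $B_{\tau/4}^+$, the function $\widetilde Z-(b'-b)y_n$ agrees with $T_\tau(u-\ell')\circ\Psi$ wherever $|z\circ\Psi|\le\tau/2$. Both functions are bounded. So \eqref{super} gives
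\begin{equation}\label{moment}
\J(\tau,\ell')=o(\E).
\end{equation}
Define
\[
\phi(s)=\int_s^\infty t^{-n-1}\Big(\int_t^{t/\tau}\sigma^{n+1}k_0(\sigma)\,d\sigma\Big)dt,\qquad\Phi(y)=y_n\phi(|y|_*).
\]
The function $\phi$ is smooth and non-increasing, equals a positive constant near $0$, and vanishes for $s\ge s_0$. Choose $k_*$ so that $\phi$ is constant in $[0,4\tau^{k_*}]$. For the operator $L=\Delta+(p-2)\partial_n^2$ and $s=|y|_*$,
\[
-L\Phi=-y_n\Big(\phi''(s)+\frac{n+1}s\phi'(s)\Big)=\tau^{-n-1}K(y/\tau)-K(y).
\]
Choose $\varphi=\Phi\hat b$ in \eqref{flat} and integrate by parts. Since $\partial_n\psi=0$, we obtain
\begin{equation}\label{carleman}
\hat b\cdot\big(J_\tau(\widetilde Z)-J_1(\widetilde Z)\big)\le|b|\int_{\{y_n>0\}}\nabla\psi\cdot\nabla\Phi+Cm(1)+o(\E).
\end{equation}
Convexity gives $y'\cdot\nabla\psi\ge\psi\ge0$. As $\phi'\le0$,
\[
\int_{\{y_n>0\}}\nabla\psi\cdot\nabla\Phi\le\int_{\{y_n>0\}}\psi(y')\,\frac{y_n\phi'(|y|_*)}{|y|_*}\,dy=-(p-1)\int\psi(y')\phi(|y'|)\,dy'\le-c\,\delta(\tau^{k_*}).
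\]
In the last step we used that the Lipschitz constant of a nonnegative convex function in $B_\rho'$ is at most $C\rho^{-1}$ times its mean value over $B_{4\rho}'$. Finally,
\[
|b'|\le|b|+\hat b\cdot(b'-b)+\frac{|b'-b|^2}{2|b|}\le|b|+\hat b\cdot J_\tau(\widetilde Z)+C\E^2,
\]
and $|J_1(\widetilde Z)|=\J(1,\ell)$. Combining this with \eqref{moment} and \eqref{carleman} proves \eqref{gain}.
\end{proof}

\begin{lemma}\label{iter}
There exists $\eps_0=\eps_0(n,N,p,\kappa)>0$ such that, if $0<\rho\le1$,
\begin{equation}\label{small}
S(1)\le1\quad\text{and}\quad\int_{B_1}\frac{|f(y)|}{\max\{|y|,\rho\}^{n-1}}\,dy\le\eps_0,
\end{equation}
then $S(\rho)\le C$.
\end{lemma}

\begin{proof}
Suppose that $S(r)\le1$ for some $r\in[\rho,\frac12]$. Then we may rescale $B_r$ to $B_1$ and replace $\rho$ by $\rho/r$, which preserves \eqref{small}. This can happen only finitely many times. We may thus assume that
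\begin{equation}\label{large}
S(r)>1\quad\text{for every }r\in[\rho,\tfrac12].
\end{equation}
Let $\eps>0$ be a small constant, to be fixed below. Let $\vartheta$ be given by Lemma \ref{dich}, and set $\eps_0=\min\{\eps,\vartheta\}$. If $\rho\ge\vartheta$, the conclusion follows from \eqref{Sscale}. Otherwise, Lemma \ref{dich} and \eqref{large} provide a radius $r_0\in[\vartheta,\frac12]$ and a model map $\ell_0$ such that
\[
\tfrac12\le|\xi_0|\le M_0,\qquad e(r_0,\ell_0)+\delta(r_0)\le\eps.
\]
Set $r_k=\tau^kr_0$, $m_k=m(r_k)$ and $\delta_k=\delta(r_k)$. Then $\delta_k\le\eps$. Also, by Fubini's theorem and \eqref{small},
\[
\sum_{k:\,r_k\ge\rho}m_k\le2\eps.
\]
We construct model maps $\ell_k$, with slopes $\xi_k$, by applying Lemma \ref{step} repeatedly after rescaling. Write $e_k=e(r_k,\ell_k)$ and $\E_k=e_k+\delta_k+m_k$. We claim that, as long as $r_k\ge\rho$, the slope $\xi_k$ satisfies \eqref{range} and $\E_k\le C\eps$, with $C$ independent of $k$ and $\eps$.

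The claim holds for $k=0$. Assume it for $k<l$, and let $r_l\ge\rho$. If $\eps$ is small, Lemma \ref{step} applies at all these steps. So $\ell_l$ is defined, and $e_{k+1}\le\frac12e_k+C(\delta_k+m_k)$ for $k<l$. Solving this recursion gives $\E_l\le C\eps$, with $C$ independent of $l$, and
\begin{equation}\label{sum}
\sum_{k<l}\E_k\le C\eps+C\sum_{k<l}\delta_k\le C\eps+C\sum_{k<l}\delta_{k+k_*}.
\end{equation}
In the interior case $\delta_k=0$, and \eqref{decay} and \eqref{sum} give $|\xi_l|\le|\xi_0|+C\eps$. In the boundary case we add up the inequalities \eqref{gain}:
\[
|\xi_l|\le|\xi_0|+C\eps-c\sum_{k<l}\delta_{k+k_*}+\varpi(\eps)\sum_{k<l}\E_k,
\]
where $\varpi$ does not depend on $l$ and $\varpi(\eps)\to0$ as $\eps\to0$. By \eqref{sum}, for small $\eps$ the negative term absorbs the part of the last sum that involves $\delta$. Hence $|\xi_l|\le|\xi_0|+C\eps$ in this case too. Thus $|\xi_l|\le M_0+1$ if $\eps$ is small.

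Suppose now that $|\xi_l|<\frac12$. Splitting $B_{r_l}$ according to whether $|u-\ell_l|\le r_l/4$ or not, we find that
\[
S(r_l)\le(3/4)^\kappa+Ce_l\le1
\]
for small $\eps$. This contradicts \eqref{large}. The claim is proved, and $\eps$ is now fixed.

For the last index $k$ with $r_k\ge\rho$, the claim gives $S(r_k)\le C$. Since $\rho>\tau r_k$, the conclusion follows from \eqref{Sscale}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By homogeneity and scaling, Lemma \ref{iter} takes the following form. If the interior or the boundary case occurs in $B_r$, and $0<\rho\le r$, then
\begin{equation}\label{final}
S(\rho)^{1/\kappa}\le CS(r)^{1/\kappa}+C\bigg(\int_{B_r}\frac{|f(y)|}{\max\{|y|,\rho\}^{n-1}}\,dy\bigg)^{\frac1{p-1}}.
\end{equation}
The system is invariant under rigid motions, so \eqref{final} can be used at any interior or boundary point.

For a.e. $x\in\Om\cap B$, the maps $(u(x+\rho y)-u(x))/\rho$ converge in $L^p(B_1)$ to $\nabla u(x)y$ as $\rho\to0$. Fix such a point $x$. Since $\kappa<p$ and $\min_a\fint_{B_1}|\xi y-a|^\kappa dy\ge c|\xi|^\kappa$ for every matrix $\xi$, the quantity $S$ centered at $x$ satisfies
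\begin{equation}\label{leb}
|\nabla u(x)|^\kappa\le C\liminf_{\rho\to0}S(\rho).
\end{equation}
Denote by $\Lambda$ the right-hand side of \eqref{locest} with $C=1$, and let $d\in(0,\infty]$ be the distance from $x$ to $\partial\Om$. If $d\ge R/4$, the interior case of \eqref{final} in $B_{R/4}(x)$, together with \eqref{leb}, gives $|\nabla u(x)|\le C\Lambda$.

If $d<R/4$, let $x_0\in\partial\Om$ be a nearest point to $x$. Then $B_{R/2}(x_0)\subset B_R(x)$, and $|y-x|\le\frac32\max\{|y-x_0|,2d\}$ for every $y$. The boundary case of \eqref{final} at $x_0$, with $r=R/2$ and $\rho=2d$, yields
\[
\fint_{B_d(x)}\Big|\frac ud\Big|^\kappa\le C\fint_{B_{2d}(x_0)}\Big|\frac u{2d}\Big|^\kappa\le C\Lambda^\kappa.
\]
The interior case of \eqref{final} in $B_d(x)$ and \eqref{leb} again give $|\nabla u(x)|\le C\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Extend $u$ and $f$ by zero outside $\Om$. Then $u$ is a solution relative to $\Om$ in every ball. Apply Theorem \ref{local} with $\kappa=p$. Since $u\in L^p(\R^n;\R^N)$, the last term in \eqref{locest} tends to $0$ as $R\to\infty$. Inequality \eqref{main} follows.
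\end{proof}

\end{document}
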